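\documentclass[a4paper]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amsthm,amssymb}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{Points of odd degree on a general diagonal quartic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

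\begin{abstract}
We give explicit conditions on the coefficients of a diagonal quartic surface under which it satisfies the Hasse principle for zero-cycles of degree one, assuming finiteness of the Tate--Shafarevich groups of the curves $y^2=x^3+dx$. Over $\Q$ the conditions hold for $100\%$ of all coefficients. For every member of an explicit family of positive density, the assumption is not needed.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field, and let $X\subset\P^3_k$ be the surface
\begin{equation}\label{eq:X}
a_0X_0^4+a_1X_1^4+a_2X_2^4+a_3X_3^4=0,\qquad a_i\in k^\times .
\end{equation}
Bright \cite{Br} proved that, if $k=\Q$ and the coefficients satisfy some explicit conditions of generality, then $X$ has no Brauer--Manin obstruction to the existence of rational points. This suggests that $X$ has global points whenever it has local ones, but it does not produce any. We show that conditions of the same kind give a point over an extension of odd degree. Since a line meets $X$ in a cycle of degree $4$, this is the same as a zero-cycle of degree $1$.

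Write $E_d$ for the elliptic curve $y^2=x^3+dx$. We use the following property of a number field $F$.
\begin{itemize}
\item[(H)] If $-d\in F^\times$ is not a square and $\Sel_2(E_d)$ has order $4$, then $\Sha(E_d)[2]=0$.
\end{itemize}
Here $\Sha(E_d)[2]$ has order at most $2$. By Cassels' theorem \cite{Ca}, (H) therefore follows from the finiteness of $\Sha(E_d)[2^\infty]$.

\begin{theorem}\label{thm:main}
Let $k$ be a number field with a real place, all of whose extensions of odd degree satisfy \textup{(H)}. Let $X$ be given by \eqref{eq:X}, and assume that:
\begin{enumerate}
\item $X$ has a zero-cycle of degree $1$ over every completion of $k$;
\item\label{it:private} for each $i$ there is a prime $p_i$ of $k$, of norm congruent to $3$ modulo $4$, at which $a_i$ has odd valuation and the other coefficients are units;
\item\label{it:fermat} for at least one $i$, the other three coefficients do not all have the same quadratic character modulo $p_i$.
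\end{enumerate}
Then $X$ has a point over an extension of $k$ of odd degree.
\end{theorem}

\begin{remark}
Condition (\ref{it:fermat}) says that the reduction at $p_i$ is not equivalent to the cone over $x^4+y^4+z^4=0$, the same cone that is exceptional in \cite{Br}. Over $\Q$, conditions (\ref{it:private}) and (\ref{it:fermat}) imply the conditions of generality in \cite[Theorem~1.1]{Br}. They hold for a set of integer quadruples of density one: a prime $p\equiv3\pmod 4$ serves as $p_i$ in both conditions with probability $\gg1/p$, independently for different $p$. The everywhere locally soluble surfaces have positive density \cite{BBL}, so the theorem applies to $100\%$ of them.
\end{remark}

The field $\Q$ satisfies (H). Indeed, the $2^\infty$-Selmer group of the curve in (H) has corank at most $1$, and for a curve $E_d$ over $\Q$ this implies that $\Sha(E_d)$ is finite. This $2$-converse theorem is proved in the preprints of Kriz \cite[Theorem~1.1]{Kr}, of Fan and Wan \cite[Theorem~1.1]{FW} (in corank one, the case we need), and of OpenAI \cite{OA} (for all elliptic curves over $\Q$); see also \cite[Corollary~1.3]{CTS}. When our argument can be run over $\Q$ itself, no hypothesis remains. Theorem~\ref{thm:crit} gives a finite criterion for this, of which the following is an instance.

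\begin{theorem}\label{thm:Q}
Let $a,b,a',b'$ be positive integers, and let $X$ be the surface $aX_0^4+bX_1^4=a'X_2^4+b'X_3^4$. Assume that:
\begin{enumerate}
\item $a\equiv b\equiv a'\equiv b'\pmod{16}$ and $a\equiv3\pmod4$;
\item each prime $p\equiv3\pmod4$ dividing $aba'b'$ divides only one coefficient, to an odd power, and each coefficient has at least five such prime factors;
\item $X(\Q_p)\ne\emptyset$ for each prime $p\equiv1\pmod4$ dividing $aba'b'$.
\end{enumerate}
Then $X$ has a point over a number field of degree $1$, $3$ or $9$.
\end{theorem}

These surfaces have positive density. We do not obtain rational points, and we have not been able to remove (H) from Theorem~\ref{thm:main}.

\subsection{Background}

The Brauer--Manin obstruction is conjectured to be the only obstruction to the existence of a zero-cycle of degree $1$ on a smooth projective variety \cite{CT}. On diagonal quartic surfaces over $\Q$ the obstruction is now well understood. The transcendental Brauer group was determined by Ieronymou and Skorobogatov \cite{IS} and by Gvirtz and Skorobogatov \cite{GS}. Santens \cite{Sa} counted the obstructed surfaces, and showed that there is no obstruction if a prime $p>16897$ divides exactly one coefficient, to the first power.

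Less is known about existence. Swinnerton-Dyer \cite{SD00} found rational points on certain surfaces with $a_0a_1a_2a_3$ a square, assuming Schinzel's hypothesis and finiteness of Tate--Shafarevich groups. He used a pencil of curves of genus one, which a general diagonal quartic does not have over $k$. For Kummer surfaces, Schinzel's hypothesis is not needed \cite{SSD,HS,Ha,Mo}, and several of those results are now unconditional over $\Q$ \cite{CTS}. Zero-cycles on surfaces dominated by products of hyperelliptic curves are studied in \cite{CTSS}.

We borrow three ideas. The splitting of the equation into two curves is that of Swinnerton-Dyer's work on diagonal cubics \cite{SD01}. Selmer groups are altered a few primes at a time, as there and in \cite{MR}. The variation of a Cassels--Tate pairing through Frobenius elements in non-abelian extensions comes from Smith \cite{Sm}, Harpaz \cite{Ha} and Morgan \cite{Mo}. The difficulty here is that our two curves have genus three. We must find points on six curves of genus one at once, and these points must be compatible with each other.

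\subsection{Outline of the proof}

Put $(a,b,a',b')=(a_0,a_1,-a_2,-a_3)$. We look for a value of $c$ such that both plane quartics
\[
C_c\colon ax^4+by^4=cz^4,\qquad C'_c\colon a'x^4+b'y^4=cz^4
\]
have points of degree $1$ or $3$. Each has three quotients of genus one. Section~\ref{sec:descent} recalls the descent theory for these and states a numerical criterion for success.

In Section~\ref{sec:squares} we choose $c$ modulo squares. This makes the relevant Selmer groups as small as possible, and gives a rational point with prescribed local behaviour on one quotient of each quartic. In Section~\ref{sec:fourth} we choose $c$ modulo fourth powers, and find matching points on the other four quotients by a higher descent. The determinant of a symmetric $3\times3$ matrix then gives the cubic points. In Section~\ref{sec:ext} we show that the criterion holds over an extension of odd degree, and in Section~\ref{sec:family} we check it directly for the surfaces of Theorem~\ref{thm:Q}.

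\section{Descent and a numerical criterion}\label{sec:descent}

Write $[K]=K^\times/K^{\times2}$, and let $\Gamma_K$ be the absolute Galois group of $K$. Hilbert symbols and local cup products take values in $\F_2$. A place is \emph{odd} if it does not divide $2\infty$. The quadratic residue character at an odd place $q$ is written $\chi_q$, also with values in $\F_2$.

For a finite set $\Sigma$ containing the places above $2\infty$, the space $V_\Sigma=\bigoplus_{v\in\Sigma}[k_v]$ has dimension $2|\Sigma|$. The sum $(\ ,\ )_\Sigma$ of the Hilbert symbols is non-degenerate on it. Let $k(\Sigma)\subset[k]$ consist of the classes unramified outside $\Sigma$. Call $\Sigma$ \emph{large} if the ring of $\Sigma$-integers is principal. By class field theory, $k(\Sigma)$ then embeds in $V_\Sigma$ as its own orthogonal complement. Together with Hilbert reciprocity, this gives the following.

\begin{lemma}\label{lem:cft}
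Let $\Sigma$ be large, let $x\in V_\Sigma$, and let $q_1,\dots,q_r\notin\Sigma$ be distinct. There is a class in $[k]$ with image $x$, ramified outside $\Sigma$ exactly at the $q_i$, if and only if $(x,s)_\Sigma=\sum_i\chi_{q_i}(s)$ for all $s\in k(\Sigma)$. Such a class is unique.
\end{lemma}

\subsection{The curves $E_d$}

We recall some standard facts; see \cite[Chapter~X]{Si} and \cite[Chapter~I]{Mi}. For a local field $K$, let $U_K(d)$ be the image of the homomorphism $x\colon E_d(K)\to[K]$, which sends $(0,0)$ to $d$. It consists of those $\beta$ for which $w^2=\beta x^4+(d/\beta)y^4$ has a $K$-point. This curve has Jacobian $E_{-4d}$. The groups $U_K(d)$ and $U_K(-4d)$ are orthogonal complements, and they are equal if $-1$ is a square in $K$. At an odd place $v$,
\begin{equation}\label{eq:local}
U_v(d)=\begin{cases}
\text{the unramified classes}&\text{if }v(d)\equiv0\pmod4,\\
\gen{-1,\sqrt{-d}}&\text{if }v(d)\equiv2\pmod4\text{ and $-d$ is a square},\\
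\gen{d}&\text{otherwise.}
\end{cases}
\end{equation}
Let $U(d)\subset[k]$ be the Selmer group defined by all the $U_v(d)$.

Suppose that $-d$ is not a square. Then $\H^1(k,E_d[2])=[k(\sqrt{-d})]$, and the Kummer map $\delta$ followed by the norm is $x$. The local Kummer images are self-orthogonal. The class of $r\in k_v^\times$ lies in the Kummer image if and only if $r\in U_v(-4d)$, and $r\cup\lambda=(r,N\lambda)_v$ for any class $\lambda$.

Given $\beta,\beta'\in U(d)$, choose a global class $\lambda$ of norm $\beta$, and local classes $\lambda_v$ of norm $\beta$ in the Kummer images. Write $\lambda=r_v\lambda_v$ with $r_v\in[k_v]$. The Cassels--Tate pairing is
\begin{equation}\label{eq:CT}
\gen{\beta,\beta'}_d=\sum_v(r_v,\beta')_v .
\end{equation}
It is alternating, and there is an exact sequence
\begin{equation}\label{eq:sel}
0\to U(-4d)/\gen{-d}\to\Sel_2(E_d)\xrightarrow{N}U(d)
\end{equation}
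in which the image of $N$ is the kernel of this pairing \cite{Ca}, \cite[I.6]{Mi}.

\subsection{Reciprocity on quadratic twists}

Let $A$ be a product of elliptic curves over $k$. Let $Y$ be a torsor under $A$ with a rational point, and let $\iota$ be an involution of $Y$ inducing $-1$ on $A$. Its fixed locus $Z$ is a torsor under $A[2]$, of class $\xi$ say. Let $Y^n$ and $A^n$ be the quadratic twists by $n$; they have the same $Z$ and the same $2$-torsion.

Let $M^*$ be the Galois module of affine functions $Z(\bar k)\to\F_2$. Taking linear parts and using the Weil pairing gives an exact sequence
\[
0\to\F_2\to M^*\to A[2]\to0 .
\]
A class $s\in\H^1(k,A[2])$ lifts to $\H^1(k,M^*)$ if and only if $s\cup\xi=0$.

\begin{lemma}\label{lem:rec}
Let $\sigma$ be a cocycle with values in $M^*$ lifting $s$. For all places $v$ and all $n\in[k_v]$ there are maps $Y^n(k_v)\to\F_2$, $Q\mapsto\sigma[Q]_v$, with the following properties.
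\begin{enumerate}
\item If $n\in k^\times$ and $Q\in Y^n(k)$, then $\sum_v\sigma[Q]_v=0$.
\item If $R\in A^n(k_v)$, then $\sigma[Q+R]_v=\sigma[Q]_v+\delta(R)\cup s$.
\item Let $v$ be odd, with $(Y,\iota)$ of good reduction and $\sigma$ unramified. If $v(n)$ is even, then $\sigma[Q]_v=0$. If $v(n)$ is odd, $s$ is trivial at $v$, and a Frobenius element $g$ at $v$ fixes $z\in Z(\bar k)$, then $\sigma[Q]_v=\sigma(g)(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $P_0\in Y(k)$, and consider the covering $A\to Y$, $x\mapsto P_0+2x$. The geometric automorphisms of $A$ lying over $1$ or $\iota$ form an elementary abelian $2$-group $M$. It consists of the translations by $A[2]$ and, for each $z\in Z(\bar k)$, the reflection $\rho_z$ fixing the points above $z$. Thus $M^*$ is dual to $M$.

A point $Q$ of $Y^n$ gives a point of the quotient stack $[Y/\iota]=[A/M]$, and hence an $M$-torsor $T_Q$. Put $\sigma[Q]_v=T_Q\cup\sigma$. Then (1) is global reciprocity, and (2) holds because $T_{Q+R}=T_Q+\delta(R)$. In (3), the torsor $T_Q$ is unramified if $v(n)$ is even. If $v(n)$ is odd, we may take $Q=z$ by (2). Its torsor is the sum of the unramified torsor of $z\in Y(k_v)$ and the class $n\otimes\rho_z$. Pairing with $\sigma$ gives $\sigma(g)(z)$.
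\end{proof}

\subsection{The criterion}

Put
\[
\alpha=-ab,\qquad d_1=-a^2bc,\qquad d_2=-ab^2c,\qquad d_3=abc^2 .
\]
A dash will always denote the same object formed from $a',b'$ and the same $c$. For a local field $K\supset k$, call $c\in K^\times$ \emph{admissible} if both $C_c$ and $C'_c$ have $K$-rational divisors of degree $1$. The quotients of $C_c$ by the three sign changes then have $K$-points, so
\begin{equation}\label{eq:known}
\gen{\alpha,d_1}\subset U_K(d_1),\qquad \gen{\alpha,d_2}\subset U_K(d_2),\qquad\gen{ac,bc}\subset U_K(d_3).
\end{equation}
Attach to $(K,c)$ the invariants
\[
t_j=\dim U_K(d_j)-1,\qquad u=\dim\bigl(U_K(d_1)\cap U_K(d_2)\bigr)-1,\qquad\epsilon=(-1,c)_K .
\]
For admissible $c$ at an odd place, \eqref{eq:local} gives the following table. In each row, those of $a,b,c$ which are not mentioned are units.
\begin{equation}\label{eq:table}
\begin{array}{l|ccc|c|r}
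&U_v(d_1)&U_v(d_2)&U_v(d_3)&(t_1,t_2,t_3)&u\\\hline
\text{all units}&\text{unr.}&\text{unr.}&\text{unr.}&(0,0,0)&0\\
v(a)\text{ odd},\ \chi_v(-1)=1&[k_v]&\gen{-ac}&\gen{ac}&(1,0,0)&0\\
v(b)\text{ odd},\ \chi_v(-1)=1&\gen{-bc}&[k_v]&\gen{bc}&(0,1,0)&0\\
v(c)\text{ odd},\ \chi_v(-1)=1&\gen{-bc}&\gen{-ac}&[k_v]&(0,0,1)&-1\\
v(c)\text{ odd},\ ax^4+b\text{ split}&\gen{ac}&\gen{ac}&\gen{ac}&(0,0,0)&0
\end{array}
\end{equation}
In the second, third and fourth rows, admissibility forces $bc$, $ac$ and $\alpha$ respectively to be squares.

\begin{theorem}\label{thm:crit}
Let $k$ satisfy \textup{(H)}. Let $S_0$ be a finite set of places, containing those above $2\infty$, outside which $a,b,a',b'$ are units. For $v\in S_0$ let $c_v\in k_v^\times$ be admissible, and write $t_j,u,t'_j,u',\epsilon$ for the sums over $S_0$ of the local invariants. Assume that:
\begin{enumerate}
\item $S_0$ contains odd places $p_a,p_b,p_{a'},p_{b'},p_c$ at which $-1$ is not a square, the indicated one of $a,b,a',b',c_v$ has odd valuation, and the other four are units;
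\item $t_1,t_2,t_1',t_2'$ are odd and at least $5$, $t_3=t_3'=1$, $u,u'\le-3$, and $\epsilon=0$.
\end{enumerate}
Then $X$ has a point over an extension of $k$ of degree $1$, $3$ or $9$.
\end{theorem}

We keep these hypotheses throughout the next two sections.

\section{Choosing $c$ modulo squares}\label{sec:squares}

Let $\Omega$ be the splitting field of $(ax^4+b)(a'x^4+b')$. Ramification at $p_a$ and $p_{a'}$ shows that its Galois group is $(\Z/4)^2\rtimes\Z/2$, with $\Z/2$ acting by inversion. So the classes in $[k]$ which become trivial in $\Omega$ form the group $\gen{-1,\alpha,\alpha'}$.

We shall choose $c_v$ at the places outside $S_0$ too. Call such a place \emph{good} if $c_v$ is a unit, and \emph{split} if it splits completely in $\Omega$ and $v(c_v)$ is odd. In both cases $c_v$ is admissible and all the local invariants vanish.

\subsection{Small Selmer groups}

\begin{lemma}\label{lem:lag}
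Let $W_1,\dots,W_9$ be subspaces of a symplectic $\F_2$-space of dimension $2m$. Suppose that the integers $\gamma_i=m-\dim W_i$ are non-negative, with $\gamma_1=\gamma_2=0$. Then there is a Lagrangian subspace $\Lambda$ with $\Lambda\cap W_1=\Lambda\cap W_2=0$ and $\dim(\Lambda\cap W_i)\le\max(0,4-\gamma_i)$ for $i\ge3$.
\end{lemma}

\begin{proof}
For any Lagrangian, $\dim(\Lambda\cap W_i^\perp)=\dim(\Lambda\cap W_i)+\gamma_i$. Suppose that the required bound holds for all $i>j$ but fails for $j$. It is enough to lower $\dim(\Lambda\cap W_j)$ while keeping the bounds for $i>j$.

Choose non-zero $e\in\Lambda\cap W_j$ and $e'\in\Lambda\cap W_j^\perp$. Call an index $i>\max(j,2)$ \emph{tight} if its bound is attained; then $\dim(\Lambda\cap W_i^\perp)\ge4$. Of the linear forms $\chi$ on $\Lambda$ with $\chi(e)=\chi(e')=1$, at most one eighth vanish on a given subspace of dimension $4$. There are at most seven tight indices, so some such $\chi$ is non-zero on $\Lambda\cap W_i^\perp$ for every tight $i$.

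The hyperplane $\Lambda_0=\ker\chi$ lies in exactly two other Lagrangians. Passing to either of them raises each intersection dimension by at most one. If $\chi$ is non-zero on $\Lambda\cap W_i^\perp$, then $W_i\cap\Lambda_0^\perp\subset\Lambda$, so the new intersection with $W_i$ is $\Lambda_0\cap W_i$. This deals with $j$ and with the tight indices. Finally, if $j=1$, then $W_2\cap\Lambda_0^\perp$ has dimension at most one, so one of the two new Lagrangians meets $W_2$ trivially.
\end{proof}

Suppose that $c_v$ has been chosen for every $v$, and that $c\in k^\times$ lies in $c_vk_v^{\times2}$ for all $v$. Let $U_j$ and $U_j^*$ be the subgroups of $[k]$ defined by the local conditions $U_v(d_j)$ and $U_v(-4d_j)$, where $d_j$ is formed from $c_v$ at the place $v$. Put
\[
B=\gen{-1,ac,bc,a'c,b'c}\subset[k],
\]
and let $\bar U_j$ be the image of $U_j$ in $[k]/B$. The valuations at $p_a,p_b,p_{a'},p_{b'}$ show that $\dim B=5$.

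\begin{proposition}\label{prop:small}
We can choose $c$ and the remaining $c_v$ so that every place outside $S_0$ is good or split, $aa'$ is a non-square at some split place, and the following statements hold together with their dashed versions:
\begin{enumerate}
\item $U_j^*=\gen{-d_j}$ for $j=1,2,3$, and $U_3=\gen{ac,bc}$;
\item $U_j\cap B=\gen{\alpha,d_j}$ and $\dim\bar U_j=t_j-1$ for $j=1,2$;
\item $\dim(\bar U_1\cap\bar U_2)\le2$, and $(\bar U_1+\bar U_2)\cap(\bar U_1'+\bar U_2')=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Enlarge $S_0$ to a set $S$ by adding $|S_0|+9$ split places at which $aa'$ is not a square, and enough good places to make $S\setminus\{p_c\}$ large. For $v\in S$ the conic $ax^2+by^2=c_vz^2$ is soluble, so $(\alpha,c_v)_v=(\alpha,a)_v$. Hence $(c_v)\in V_S$ is orthogonal to $\alpha$, and similarly to $\alpha'$. It is orthogonal to $-1$ because $\epsilon=0$. Chebotarev's theorem and Lemma~\ref{lem:cft} give a class $c$ with these local components, ramified outside $S$ at a single place, which splits in $\Omega$. Add this place to $S$.

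\emph{Choice of a Lagrangian.} Put $\U_j=\bigoplus_{v\in S}U_v(d_j)$. Since $-1\in B$, the space $B^\perp/B$ formed inside $V_S$ is symplectic. For $W\subset V_S$, let $\bar W$ be the image of $W\cap B^\perp$ in it. This operation commutes with orthogonal complements, and
\[
\gamma(W):=\tfrac12\dim(B^\perp/B)-\dim\bar W=|S|-\dim W-\dim(B\cap W^\perp)+\dim(B\cap W).
\]
The conditions \eqref{eq:table} at $p_a,p_b,p_{a'},p_{b'}$ show that $B\cap\U_j$ is the group of order $4$ in \eqref{eq:known}, that $B\cap\U_j^\perp=\gen{-d_j}$, and that $B\cap(\U_1\cap\U_2)^\perp=\gen{ac,bc}$. Therefore
\[
\gamma(\U_j^\perp)=t_j-1,\qquad\gamma(\U_1\cap\U_2)=-u-1\ge2 .
\]
The space $W_0=(\U_1+\U_2)\cap(\U_1'+\U_2')$ has trivial component at each split place where $aa'$ is not a square, so $\gamma(W_0)\ge4$.

Apply Lemma~\ref{lem:lag} to the nine spaces coming from $\U_3^\perp$, $\U_3'^\perp$, the other four $\U_j^\perp$ and $\U_j'^\perp$, the two intersections, and $W_0$. We obtain a Lagrangian $\Lambda\supset B$ in $V_S$. Statements (1)--(3) hold with $\Lambda\cap\U_j$ and $\Lambda\cap\U_j^\perp$ in place of $U_j$ and $U_j^*$. For (3) we use that $B\cap(\U_1+\U_2)=\gen{-1,ac,bc}$ is spanned by $B\cap\U_1$ and $B\cap\U_2$, and that this group and its dashed version span $B$.

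\emph{Realising it.} We alter $c$, without changing its image in $V_S$, by introducing a set $T$ of split places at which $aa'$ is a square. Let $\Lambda(c)$ consist of the classes in $k(S\cup T)$ which lie in $\gen{ac}$ at each place of $T$. By \eqref{eq:table}, it is enough to arrange that $\Lambda(c)$ maps isomorphically onto $\Lambda$. Initially $T$ is empty and $\Lambda(c)=k(S)$ is a Lagrangian containing $B$. Transvections generate the symplectic group, which is transitive on Lagrangians. So it suffices to realise the map $s\mapsto s+(s,x)_Sx$ for a given $x\in B^\perp\setminus B$.

Choose $y\in V_S$ orthogonal to $-1$ and $x$, and not orthogonal to any of $ac$, $bc$, $a'c$, $b'c$. Put $x_1=x_3=y$ and $x_2=x_4=x+y$; these span an isotropic subspace. By Chebotarev's theorem and Lemma~\ref{lem:cft}, we can choose successively new places $q_1,\dots,q_4$, split in $\Omega$, and classes $\pi_1,\dots,\pi_4$ as follows. The class $\pi_i$ has image $x_i$ in $V_S$, and outside $S$ it ramifies exactly at $q_i$. It is trivial at $T$ and at $q_j$ for $j<i$, except that $\pi_4$ is the non-trivial unramified class at $q_3$.

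By reciprocity, $\chi_{q_i}(s)=(s,x_i)_S$ for $s\in k(S\cup T)$. Also, for $i\ne j$, we have $\chi_{q_i}(\pi_j)=1$ exactly when $\{i,j\}=\{3,4\}$. Replace $c$ by $c\pi_1\pi_2\pi_3\pi_4$. A class $s\prod\pi_i^{e_i}$ lies in the new $\Lambda(c)$ if and only if $s$ lies in the old one and
\[
(s,x_i)_S+e_i+\sum_{j\ne i}(e_i+e_j)\chi_{q_i}(\pi_j)=0\qquad(1\le i\le4).
\]
The unique solution is $e_1=e_4=(s,y)_S$ and $e_2=e_3=(s,x+y)_S$. The resulting class has image $s+(s,x)_Sx$ in $V_S$, as required.
\end{proof}

\subsection{Points on the first two quotients}

Let $D$ be the curve $ax^4+by^4=cw^2$, with Jacobian $E=E_{-4d_3}$. It is everywhere locally soluble. By \eqref{eq:sel} and Proposition~\ref{prop:small}, the group $\Sel_2(E)$ has order $4$. So (H) gives
\begin{equation}\label{eq:D}
D(k)\ne\emptyset,\qquad\Sel_2(E)=E(k)/2E(k),
\end{equation}
and likewise for $D'$.

For $\nu\in k_v^\times$ there is a map $C_{c\nu^2}\to D$ given by $w=\nu z^2$. Say that $\nu$ is \emph{compatible} with $P\in D(k)$ if some $k_v$-rational divisor of degree $1$ on $C_{c\nu^2}$ has image congruent to $P$ modulo $2E(k_v)$. This depends only on the class of $\nu$ in $[k_v]$. Put $S_1=S_0\setminus\{p_a,p_b,p_{a'},p_{b'},p_c\}$.

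\begin{proposition}\label{prop:approx}
We can replace $p_c$ by another place of the same kind, and change $c$, so that Proposition~\ref{prop:small} remains true and the following holds. There are $P\in D(k)$ and $P'\in D'(k)$ such that, for each $v\in S_1$, some $\nu$ with $c\nu^2=c_v$ is compatible with both.
\end{proposition}

\begin{proof}
Take $Y=D\times D'$ and $A=E\times E'$, with $\iota$ changing the signs of $w$ and $w'$. Then $\Gamma_k$ acts transitively on $Z$ through $\Gal(\Omega/k)$. Write $\xi=\xi_1+\xi_2$ according to the two factors. For $v\in S_1$, divisors of degree $1$ on $C_{c_v}$ and $C'_{c_v}$, together with one choice of $\nu=\sqrt{c_v/c}$, give a point $Q_v\in Y(k_v)$. Changing the sign of $\nu$ gives $\iota Q_v$, and $\delta(Q_v-\iota Q_v)=\xi$. So we want a rational point $Q$ with $\delta(Q-Q_v)\in\gen\xi$ for all $v\in S_1$.

Let $\Sigma=(S\cup T)\setminus\{p_c\}$, and let $\pi\in[k]$ ramify outside $\Sigma$ exactly at $p_c$. Let $g$ be a Frobenius element at $p_c$. It fixes some $z\in Z$, since $-b/a$ and $-b'/a'$ are squares, and hence fourth powers, at $p_c$. Suppose that $q$ is a new place with Frobenius $g$ in $\Omega(\sqrt{k(\Sigma)})$. Lemma~\ref{lem:cft} gives a class $\pi_q$ which agrees with $\pi$ on $\Sigma$ and ramifies outside $\Sigma$ exactly at $q$. Put $n=\pi\pi_q$, and replace $p_c$ by $q$ and $c$ by $cn$. The old $p_c$ becomes good. The substitution $\pi\mapsto\pi_q$ respects all the local conditions, so Proposition~\ref{prop:small} and \eqref{eq:D} persist. It remains to choose $q$.

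Let $R\subset\H^1(k,A[2])$ consist of the classes which are orthogonal to $\xi$ at each $v\in S_1$ and lie in the Kummer image of $A^n$ elsewhere. At $q$ the Kummer image is spanned by the classes of the rational $2$-torsion points, and its non-zero elements are ramified. So $R$ is the direct sum of these classes and the subgroup $R_0$ of classes trivial at $q$. Now $q$ is inert in $k(\sqrt{ab})$ and in $k(\sqrt{a'b'})$. An unramified class is therefore trivial at $q$ if and only if its two norms are squares there. It follows that $R_0$ does not depend on $q$. It contains $\xi_1$ and $\xi_2$.

Each $s\in R_0$ is orthogonal to $\xi$ at every place, so we can choose lifts $\sigma_s$ to $M^*$, linear in $s$. Take a finite set $\Sigma_1\supset\Sigma\cup\{p_c\}$ outside which they are unramified, and put $\Omega_1=\Omega(\sqrt{k(\Sigma_1)})$. Given $h\in\Gamma_{\Omega_1}$, choose $q\notin\Sigma_1$ with Frobenius $gh$ in a finite Galois extension containing $\Omega_1$ through which the $\sigma_s$ factor. By reciprocity, the classes of $n$ at $\Sigma_1$ do not depend on $h$. For $Q\in Y^n(k)$, Lemma~\ref{lem:rec} now gives
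\begin{equation}\label{eq:defect}
\sum_{v\in S_1}\delta(Q-Q_v)\cup s=\phi(s)+\sigma_s(h)(z)\qquad(s\in R_0),
\end{equation}
where the linear form $\phi$ is independent of $h$ and $Q$. The left side vanishes on Selmer classes. Taking $h=1$ shows that $\phi(\xi_1)=\phi(\xi_2)=0$.

We claim that, if $\sigma_s(h)(z)=0$ for all $h\in\Gamma_{\Omega_1}$, then $s\in\gen{\xi_1,\xi_2}$. On $\Gamma_\Omega$ the cocycle $\sigma_s$ is an equivariant homomorphism, and by transitivity on $Z$ it vanishes on $\Gamma_{\Omega_1}$. Since $\Gamma_k$ acts trivially on $\Gal(\Omega_1/\Omega)$, its values on $\Gamma_\Omega$ are invariant functions, hence constants. So $s$ becomes trivial over $\Omega$. Its first component $s_1\in[k(\sqrt{ab})]$ is unramified at $p_{a'}$, and therefore already becomes trivial in the splitting field of $ax^4+b$. That field is biquadratic over $k(\sqrt{ab})$, and $\xi_1$ has norm $\alpha\neq1$, so $s_1\in\gen{-1,\xi_1}$. But $-1\notin U_{p_a}(d_3)$, so the local condition at $p_a$ gives $s_1\in\gen{\xi_1}$. The second component is treated in the same way, and the claim follows.

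By the claim, we can choose $h$ so that \eqref{eq:defect} vanishes identically. Then the family $(\delta(Q-Q_v))_{v\in S_1}$ is orthogonal to $R$. By Poitou--Tate duality, it agrees modulo $\xi$ at each $v\in S_1$ with a global class which lies in the Kummer image outside $S_1$. That class belongs to $\Sel_2(A^n)$, so by \eqref{eq:D} it comes from a point of $A^n(k)$. Subtract this point from $Q$.
\end{proof}

From now on we fix $c$, $P$ and $P'$ as in the proposition.

\begin{lemma}\label{lem:nu}
For every place $v$ there is $\nu_v$, compatible with $P$ and $P'$, such that $c\nu_v^2$ and $c_v$ define the same groups $U_v(d_j)$ and $U_v(d_j')$. At $p_c$ and at the split places, every $\nu_v$ has these properties.
\end{lemma}

\begin{proof}
The places of $S_1$ have been dealt with. Suppose that $v$ is odd and $a,b,c\nu^2$ are units. The map $C_{c\nu^2}\to D$ is a ramified double cover with good reduction, so the induced map of reduced Jacobians has connected kernel. By Lang's theorem and Hensel's lemma, some divisor of degree $1$ has image with the same reduction as $P$. The kernel of reduction is $2$-divisible, so $\nu$ is compatible with $P$. This handles the good places.

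At $p_a$, write $P=(x_0:y_0:w_0)$ and take $\nu=w_0$, which is clearly compatible with $P$. The valuation of $c\nu^2=ax_0^4+by_0^4$ is even, so $c\nu^2\in bk_v^{\times4}=c_vk_v^{\times4}$. The previous paragraph gives compatibility with $P'$. The places $p_b,p_{a'},p_{b'}$ are similar.

At the remaining places $v(c)$ is odd, so the local groups depend only on the square class of $c$. The curve $D$ has reduction of type $\mathrm I_0^*$, and its components of multiplicity one correspond to the roots of $ax^4+b$. Hence $P$ lies on the same component as a $k_v$-point with $w=0$. The two are congruent modulo $2E(k_v)$, and the second lifts to every $C_{c\nu^2}$.
\end{proof}

\section{Choosing $c$ modulo fourth powers}\label{sec:fourth}

No coordinate of $P$ or $P'$ vanishes, because $\dim B=5$. After changing $a,b,a',b'$ by fourth powers, we may assume that $P=(1:1:w)$ and $P'=(1:1:w')$. Thus $a+b=cw^2$. Put
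\[
f_1=t^2-2at-ab,\qquad f_2=t^2+2bt-ab,\qquad f_3=t^2+ab .
\]
Then $bf_1^2+af_2^2=(a+b)f_3^2$. If $\nu=wn$, the curve $C_{c\nu^2}$ is the cover of the $t$-line given by
\begin{equation}\label{eq:cover}
(y^2:x^2:nz^2)=(f_1:f_2:f_3).
\end{equation}
The curve $D$ is obtained by adjoining $\sqrt{f_1f_2}$, and $P$ lies over $t=\infty$.

Let $\theta_j$ be a root of $f_j$. These roots generate the quadratic fields $L_1=k(\sqrt{ac})$, $L_2=k(\sqrt{bc})$ and $L=k(\sqrt\alpha)$. For $m\in L^\times$ of norm $n$, and $j=1,2$, define curves by
\begin{align*}
F_j(m)&\colon\quad t-\theta_js=\omega^2,\quad t-\theta_3s=m\zeta^2\qquad(\omega\in L_j,\ \zeta\in L),\\
G_j^n&\colon\quad f_j(t,s)=p^2,\quad f_3(t,s)=nr^2 .
\end{align*}
In the first we eliminate $t$ and $s$, so that both are smooth intersections of two quadrics in $\P^3$.

The curve $G_j^n$ is an unramified double cover of the curve obtained by adjoining $\sqrt{nf_jf_3}$. The latter is the quotient of $C_{c\nu^2}$ with Jacobian $E_{-4d_j}$, where $d_j$ is now formed from $c\nu^2$. Neither of $\pm d_j$ is a square, so the Jacobian of $G_j^n$ is $E_{d_j}$. Taking norms gives an unramified double cover $F_j(m)\to G_j^n$, whose twist by a scalar $\kappa$ is $F_j(m\kappa)$. The fibres of this cover over two points differ by the image of their difference under the map $x$ of Section~\ref{sec:descent}.

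We regard $G_j^n$ as the twist of $G_j^1$ by the involution $r\mapsto-r$. The curve $G_j^1$ has rational points with $s=0$, so Lemma~\ref{lem:rec} applies. The fixed locus $Z_j$ is the spectrum of $L(\sqrt{\eta_j})$, where $\eta_j=f_j(\theta_3)$. Its class $\xi_j\in\H^1(k,E_{d_j}[2])$ has norm $\alpha$, because the rational $2$-torsion point acts by $(p,r)\mapsto(-p,-r)$.

Modulo squares, $\eta_1=-2a(b+\theta_3)$ has norm $bc$, and $\eta_2=2b(\theta_3-a)$ has norm $ac$. Taking norms from $LL'$ to $L'$ and to $L$, we find that
\begin{equation}\label{eq:indep}
\eta_1,\eta_2,\eta_1',\eta_2'\text{ are independent in $[LL']$ modulo the image of }[k].
\end{equation}

\subsection{Construction of cubic points}

\begin{lemma}\label{lem:cubic}
If $F_1(m)$ and $F_2(m)$ have rational points, and $\nu=wN(m)$, then $C_{c\nu^2}$ has a point over an extension of degree $1$ or $3$.
\end{lemma}

\begin{proof}
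Let $(t_j,s_j)$ come from a rational point of $F_j(m)$, and put $l_j=t_j-s_jt\in k[t]$. If some $s_j=0$, then $n$ is a square and $t=\infty$ solves \eqref{eq:cover}. If $l_1$ and $l_2$ have a common root, then that root solves \eqref{eq:cover}. We may exclude both cases.

Now $l_j$ is a square modulo $f_j$, and $l_1l_2$ is a square modulo $f_3$. So there are polynomials $r_j$ of degree at most $1$, and constants $e_j$, with
\[
r_1^2-l_1=e_1f_1,\qquad r_2^2-l_2=e_2f_2,\qquad r_3^2-l_1l_2=e_3f_3 .
\]
None of $l_1,l_2,l_1l_2$ is a square, so $e_j\ne0$. Leading coefficients show that $e_1$ and $e_2$ are squares. Evaluation at the root of $l_1$ shows that $e_3\in nk^{\times2}$. Regard the entries of
\[
\begin{pmatrix}1&r_1&r_2\\r_1&l_1&r_3\\r_2&r_3&l_2\end{pmatrix}
\]
as binary linear forms. The determinant is a cubic form, so it has a zero over an extension of degree $1$ or $3$. At this zero the adjugate matrix is symmetric of rank at most one. Its diagonal entries $-e_jf_j$ are therefore a common multiple of three squares, and they do not all vanish. This solves \eqref{eq:cover}.
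\end{proof}

\subsection{Local solubility}

\begin{lemma}\label{lem:mv}
If $\nu\in k_v^\times$ is compatible with $P$, then there is $m\in(L\otimes k_v)^\times$, with $wN(m)=\nu$ in $[k_v]$, such that $F_1(m)$ and $F_2(m)$ have $k_v$-points. Whenever $F_j(m)$ has a $k_v$-point, the symbol $(\eta_j,m)$ vanishes at each place of $L$ above $v$.
\end{lemma}

\begin{proof}
We use the standard descent map \cite[\S5]{PS}. On a curve $y^2=f(t)$ with $f$ a separable quartic, evaluation of $t-\theta$ on divisors induces a homomorphism from divisor classes to $[k_v[\theta]/(f(\theta))]/k_v^\times$. It is locally constant on rational points, and trivial on rational points over $t=\infty$.

Take a divisor showing compatibility, supported away from $f_1f_2f_3=0$ and $t=\infty$. Let $m_j$ be the value of $t-\theta_j$ on it. The descent map for $D$ shows that, after multiplying all three $m_j$ by a common scalar, $m_1$ and $m_2$ are squares. Put $m=m_3$. The divisor has degree $1$, so \eqref{eq:cover} gives $N(m)=\nu/w$ in $[k_v]$. On the curve $y^2=nf_jf_3$ the image of the divisor is linearly equivalent to a $k_v$-point, whose descent class is $(1,m)$. A general nearby point lifts to $F_j(m)$.

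For the last statement, regard $t$ and $s$ as functions on the affine plane with coordinate $\omega$. Along $t=\theta_3s$ we have $\eta_js^2=N(\omega)^2$. Hence the quaternion algebra $(\eta_j,t-\theta_3s)$ is unramified on $\mathbb A^2_L$, and so is constant. It is trivial at $\omega=1$. Evaluate it at a general $k_v$-point of $F_j(m)$.
\end{proof}

Call $(m,m')\in L^\times\times L'^\times$ \emph{suitable} if:
\begin{itemize}
\item the four curves $F_j(m)$, $F_j'(m')$ are everywhere locally soluble;
\item $\nu=wN(m)$ and $w'N(m')$ agree modulo squares;
\item for every $v$, the elements $c\nu^2$ and $c_v$ define the same groups $U_v(d_j)$ and $U_v(d_j')$.
\end{itemize}
Call $g\in\Gamma_{LL'}$ \emph{auxiliary} if it fixes the square roots of $-1,\eta_1,\eta_2,\eta_1',\eta_2'$ and moves those of $ac$ and $a'c$. Such elements exist by \eqref{eq:indep}.

Let $\Sigma$ now be a finite set which contains $S_0$ and the split places, is large for $k$, $L$ and $L'$, and outside which $a,b,a',b',c,w,w'$ are units. An \emph{auxiliary place} is a place $q\notin\Sigma$, together with a prime of $LL'$ above it whose Frobenius is auxiliary. Write $\mathfrak q$ and $\mathfrak q'$ for the primes of $L$ and $L'$ below this prime.

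Suppose that $m$ has odd valuation at $\mathfrak q$ and even valuation at its conjugate. Then $F_j(m)$ has a $k_q$-point. To see this, take $s$ a unit and $t\equiv\theta_3s\pmod{\mathfrak q}$. The element $t-\theta_js$ is a unit of square norm in the unramified quadratic field $L_j\otimes k_q$, so it is a square. We can choose $s$ to give $t-\theta_3s$ the class of $m$ at the conjugate of $\mathfrak q$, and then choose $t$ to do the same at $\mathfrak q$. Moreover, $d_j$ has valuation $2$ modulo $4$ at $q$, and $\pm d_j$ are non-squares there. By \eqref{eq:local}, $U_q(d_j)$ is still the unramified subgroup.

\begin{lemma}\label{lem:suitable}
A suitable pair exists.
\end{lemma}

\begin{proof}
For $v\in\Sigma$ choose $\nu_v,m_v,m_v'$ by Lemmas~\ref{lem:nu} and~\ref{lem:mv}. It is enough to find $m,m'$ with these local square classes which ramify outside $\Sigma$ exactly at the primes $\mathfrak q,\mathfrak q'$ belonging to a finite set of auxiliary places. Indeed, the four curves have good reduction at all other places. Also $ww'N(m)N(m')$ is unramified outside $\Sigma$ and trivial on $\Sigma$, so it is a square.

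Define a linear form on $L(\Sigma)\times L'(\Sigma)$ by
\[
\Psi(\rho,\rho')=((m_v),\rho)_\Sigma+((m'_v),\rho')_\Sigma .
\]
Each $g\in\Gamma_{LL'}$ also defines a linear form, by its action on $\sqrt{\rho\rho'}$. By Lemma~\ref{lem:cft} and Chebotarev's theorem, we need $\Psi$ to be a sum of forms of auxiliary elements. Equivalently, $\Psi$ must vanish whenever $\rho\rho'$ lies in $\gen{-1,aa',\eta_1,\eta_2,\eta_1',\eta_2'}\subset[LL']$.

By Lemma~\ref{lem:mv}, $\Psi$ vanishes on $(\eta_j,1)$ and $(1,\eta_j')$. For $r\in k(\Sigma)$ we have
\[
\Psi(r,1)=\Psi(1,r)=\sum_{v\in\Sigma}(\nu_v,r)_v .
\]
Changing $\nu_v$ at $p_c$, we make $\Psi(-1,1)=0$. Changing it at a split place where $aa'$ is not a square, we also make $\Psi(aa',1)=0$.

It remains to treat the pairs with $\rho\rho'$ trivial in $[LL']$. Taking norms to $L'$ shows that $N(\rho)\in\gen{\alpha'}$ in $[k]$. The pairs with $N(\rho)=1$ have the form $(r,r)$, and $\Psi$ vanishes on them. They form a subgroup of index at most two. If $\Psi$ is non-zero on the other coset, multiply $m_v$ at $v=p_{a'}$ by a non-square unit of $k_v$. This unit lies in $U_v(d_1)\cap U_v(d_2)$, so local solubility is preserved. The value of $\Psi$ changes on that coset, because $v(\alpha')$ is odd, and the earlier conditions still hold.
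\end{proof}

A suitable pair can be \emph{modified} as follows. Enlarge $\Sigma$ to contain the ramification of $m$, $m'$ and any other classes under consideration. Take auxiliary elements $g_1,\dots,g_r$ whose linear forms sum to zero. Choose distinct auxiliary places having these Frobenius elements in any prescribed finite Galois extension. By Lemma~\ref{lem:cft}, there are classes in $[L]$ and $[L']$ which are trivial on $\Sigma$ and ramify outside $\Sigma$ exactly at the chosen primes. Multiplying $m,m'$ by them gives another suitable pair.

\subsection{Global solubility}

For a suitable pair we have $U(d_j)=U_j$. The classes $d_j$ and $\alpha=N(\xi_j)$ are norms of Selmer classes, so \eqref{eq:CT} induces an alternating form on $\bar U_j$.

\begin{lemma}\label{lem:nondeg}
There is a suitable pair for which the forms on $\bar U_1,\bar U_2,\bar U_1',\bar U_2'$ are all non-degenerate.
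\end{lemma}

\begin{proof}
Modify a suitable pair using places $q_1,\dots,q_r$. In \eqref{eq:CT}, only the terms at the $q_i$ change. The place $q_i$ is inert in $k(\sqrt{-d_j})$, and $\lambda$ is unramified there. If $\chi_{q_i}(\beta)=0$, then $\lambda$ is locally trivial and the term is zero. Otherwise we may take $\lambda_{q_i}$ to be the class $-\sqrt{-d_j}$ of $(0,0)$, which has odd valuation. The term is then $\chi_{q_i}(\beta')$. So all four forms change by $\sum_i\chi_{q_i}\otimes\chi_{q_i}$.

Let $\psi_1,\psi_2$ be characters of $k(\Sigma)/B$. By \eqref{eq:indep}, they are induced by elements $h_1,h_2\in\Gamma_{LL'}$ fixing the square roots of the four $\eta$'s. For auxiliary $g$, modification by $g,gh_1,gh_2,gh_1h_2$ adds $\psi_1\otimes\psi_2+\psi_2\otimes\psi_1$. By repeating this we can add any alternating form on $\bar U_1+\bar U_2+\bar U_1'+\bar U_2'$.

By Proposition~\ref{prop:small}, the dashed and undashed spaces may be treated separately. Each $\bar U_j$ has even dimension at least $4$. First make the form on $\bar U_1$ non-degenerate. This prescribes the form on $\bar U_2$ only on a subspace of dimension at most $2$, and any alternating form on such a subspace has a non-degenerate extension.
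\end{proof}

For such a pair, \eqref{eq:sel} shows that $\Sel_2(E_{d_j})$ has order $4$. By (H), the curve $G_j^n$ has a rational point, and
\begin{equation}\label{eq:MW}
x(E_{d_j}(k))=\gen{\alpha,d_j}.
\end{equation}
A rational point of $G_j^n$ lifts to $F_j(m\kappa_j)$ for some $\kappa_j\in[k]$. Since $F_j(m)$ is everywhere locally soluble, $\kappa_j\in U_j$. By \eqref{eq:MW}, the curve $F_j(m)$ has a rational point if $\kappa_j$ vanishes in $\bar U_j$.

\begin{lemma}\label{lem:kappa}
There is a suitable pair for which all four curves $F_j(m)$, $F_j'(m')$ have rational points.
\end{lemma}

\begin{proof}
Start with a pair as in Lemma~\ref{lem:nondeg}, and fix an auxiliary element $g$. It moves $\sqrt{d_j}$, so we can lift a basis of $\bar U_j$ to classes $\beta\in U_j$ whose square roots are fixed by $g$.

For each such $\beta$, choose $\lambda_\beta\in\H^1(k,E_{d_j}[2])$ of norm $\beta$. At a place where $\alpha$ is a square, $\xi_j$ comes from some $r\in U_v(-4d_j)$, so $\xi_j\cup\lambda_\beta=(r,\beta)_v=0$. The Brauer class $\xi_j\cup\lambda_\beta$ is therefore split by $L$, and equals $(r_0,\alpha)$ for some $r_0\in k^\times$. Replacing $\lambda_\beta$ by $r_0\lambda_\beta$ makes it zero. Hence $\lambda_\beta$ lifts to a cocycle $\sigma_\beta$ as in Lemma~\ref{lem:rec}.

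Let $Q\in G_j^n(k)$ lift to $F_j(m\kappa_j)$, and let $Q_v\in G_j^n(k_v)$ lift to $F_j(m)$. The class $\delta(Q-Q_v)$ has norm $\kappa_j$. So it equals $r_v\lambda$, where $r_v\in[k_v]$ and $\lambda$ is a global class of norm $\kappa_j$. By Lemma~\ref{lem:rec} and reciprocity,
\begin{equation}\label{eq:kappa}
\sum_v\sigma_\beta[Q_v]_v=\sum_v\delta(Q-Q_v)\cup\lambda_\beta=\sum_v(r_v,\beta)_v=\gen{\kappa_j,\beta}_{d_j}.
\end{equation}

Let $K=k(\sqrt B)$, which contains $LL'$, and let $h$ be a product of commutators in $\Gamma_K$. Then $gh$ is auxiliary and has the same linear form as $g$. Modify the pair using $g$ and $gh$. The four alternating forms do not change, so \eqref{eq:kappa} also holds for the new pair. On its left side we may keep the same points at the places of $\Sigma$. At the two new places $\lambda_\beta$ is trivial. Let $z\in Z_j$ be a point over $t=\theta_3$; it is fixed by $g$ and $h$. By Lemma~\ref{lem:rec}(3), the value of $\gen{\kappa_j,\beta}_{d_j}$ changes by
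\[
\sigma_\beta(g)(z)+\sigma_\beta(gh)(z)=\sigma_\beta(h)(z).
\]

Regard $\eta_j$ and $\beta$ as quadratic characters of $\Gamma_K$. This group acts trivially on $E_{d_j}[2]$, and it translates $Z_j$ by $(0,0)$ according to the character $\eta_j$. The cocycle relation therefore gives
\[
\sigma_\beta([h_1,h_2])(z)=\eta_j(h_1)\beta(h_2)+\eta_j(h_2)\beta(h_1)\qquad(h_1,h_2\in\Gamma_K).
\]
By \eqref{eq:indep}, we can take $h_1$ non-trivial on any one of the four $\eta$'s and trivial on the others. We can take $h_2$ trivial on all four and inducing any character of $k(\Sigma)/B$. So a product of four commutators produces arbitrary changes in the four linear forms $\gen{\kappa_j,\cdot}_{d_j}$ and $\gen{\kappa_j',\cdot}_{d_j'}$. Choose $h$ to make them all zero. By non-degeneracy, each $\kappa_j$ and $\kappa'_j$ then vanishes modulo $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
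By Lemmas~\ref{lem:kappa} and~\ref{lem:cubic}, the curves $C_{c\nu^2}$ and $C'_{c\nu^2}$ have points $(x:y:z)$ and $(x':y':z')$ over fields of degree $1$ or $3$. Some compositum of these fields has degree $1$, $3$ or $9$. Neither $\alpha$ nor $\alpha'$ becomes a square in it, so $zz'\ne0$. Then $(xz':yz':x'z:y'z)$ is a point of $X$.
\end{proof}

\section{Passing to an extension of odd degree}\label{sec:ext}

We use the fact that \'etale algebras of a common degree, given at finitely many places of $k$, are the completions of some field extension of that degree. This follows from weak approximation and Krasner's lemma.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The hypotheses are preserved by extensions of odd degree, since each place has an extension of odd local degree. There are only finitely many $v$ with $X(k_v)=\emptyset$, so after such an extension we may assume that $X$ is everywhere locally soluble. Name the primes in condition (\ref{it:private}) $p_a,p_b,p_{a'},p_{b'}$. By condition (\ref{it:fermat}), we can number the coefficients so that $\alpha'$ is a square at $p_a$.

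Let $S_0$ contain the places above $2\infty$ and those where some coefficient is not a unit. At $p_a,p_b,p_{a'},p_{b'}$ take $c_v=b,a,b',a'$ respectively. These are admissible, since one curve has an obvious point and the other has good reduction. At the other places of $S_0$, take $c_v$ to be a non-zero value of $aX_0^4+bX_1^4$ on $X(k_v)$. Add a place $p_c$ at which $\alpha,\alpha'$ are squares and $-1$ is not, with $c_v$ a uniformiser.

At each $v\in S_0$ we keep a list of pairs $(K,c)$, where $K/k_v$ is finite and $c\in K^\times$ is admissible. We begin with the single pair $(k_v,c_v)$. The following operations keep the total degree of each list odd. We record their effects on the sums $\mathbf t=(t_1,t_2,t_3\mid t_1',t_2',t_3')$ and $\epsilon$, using \eqref{eq:local} and \eqref{eq:table}.
\begin{itemize}
\item[(A)] Add $(k_v(\sqrt{ab}),c_v)$ at $p_a$ or $p_b$. This adds $(0,1,-1)$ or $(1,0,-1)$ to the first half of $\mathbf t$. It does not change $u,u',\epsilon$. There is also a dashed version.
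\item[(B)] Add two copies of $(k_v,c_v)$ at one of $p_a,p_b,p_{a'},p_{b'}$. This adds $2$ to one of $t_1,t_2,t_1',t_2'$, and changes nothing else.
\item[(C)] Add to $S_0$ another place like $p_c$. This adds $(0,0,1\mid0,0,1)$ to $\mathbf t$, changes $\epsilon$, and lowers $u$ and $u'$ by $1$.
\item[(D)] Add $(k_v,b)$ and $(k_v,a)$ at $p_a$. The second pair is admissible because $-b'/a'$ is a fourth power there. This adds $(1,1,0\mid0,0,1)$ to $\mathbf t$, and changes $\epsilon$.
\item[(E)] At every $v\mid2\infty$, add the factors of $k_v\otimes_kk(\sqrt{-1})$, with $c=c_v$. Each factor $K$ has $t_j=t_j'=\frac12\dim[K]-1$, and these numbers sum to zero. So $\mathbf t$ and $\epsilon$ do not change, and $u,u'$ do not increase.
\item[(F)] Proceed as in (E), but at one real place add two copies of $(\R,c_v)$ instead of $(\mathbb C,c_v)$. This changes every entry of $\mathbf t$ by an odd number, and does not change $\epsilon$.
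\end{itemize}

Modulo $2$, the operations (A) give all vectors with even sum in each half. On the triple $(\sum t_j,\sum t_j',\epsilon)$, the operations (C), (D) and (F) act by $(1,1,1)$, $(0,1,1)$ and $(1,1,0)$, which span $\F_2^3$. So we can make every entry of $\mathbf t$ odd, with $\epsilon=0$. Next apply (C) an even number of times, until $u,u'\le-3$ and $t_3,t_3'\ge1$. Apply operations (A) in equal pairs until $t_3=t_3'=1$. Then apply (B) until the other entries are at least $5$.

The lists above $2\infty$ all have the same total degree. We bring all the lists to one odd total degree by repeating (E), and by adding unramified quadratic extensions at the odd places. The latter contain $\sqrt{-1}$, so they too leave $\mathbf t$ and $\epsilon$ unchanged and do not increase $u,u'$. Let $F/k$ be an extension whose completions above $S_0$ are the fields in these lists. It has odd degree, and Theorem~\ref{thm:crit} applies to $X$ over $F$.
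\end{proof}

\section{An unconditional family}\label{sec:family}

\begin{proof}[Proof of Theorem~\ref{thm:Q}]
We check the hypotheses of Theorem~\ref{thm:crit} over $\Q$. The calculations for the two curves are the same.

At the real place take $c_v=1$. Then $d_1,d_2<0<d_3$, so $(t_1,t_2,t_3)=(0,0,-1)$ and $u=\epsilon=0$.

At $2$ take $c_v=a$, which is admissible because $a/a'$ is a fourth power in $\Q_2$. Modulo fourth powers, $d_1=d_2=-1$ and $d_3=1$. The curve $E_{-4}$ has $\Q_2$-points with $x=2,-2,5$, so $U_2(1)$ is trivial. The curve $E_4$ has $\Q_2$-points with $x=2,5$, so $U_2(-1)=\gen{-1}$. Thus $(t_1,t_2,t_3)=(0,0,-1)$, $u=0$ and $\epsilon=1$.

At a prime $p\equiv1\pmod4$ dividing $aba'b'$, take $c_v$ from a local point. Then $t_j=0$, $u\le0$ and $\epsilon=0$. At a prime $p\equiv3\pmod4$ dividing $a,b,a'$ or $b'$, take $c_v=b,a,b'$ or $a'$ respectively. Finally, add three primes $q\equiv3\pmod4$ at which $\alpha$ and $\alpha'$ are non-zero squares, with $c_q=q$.

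Summing with the help of \eqref{eq:table}, we get $t_3=1$, $u\le-3$ and $\epsilon=0$. The sum $t_1$ is the number of primes $p\equiv3\pmod4$ dividing $a$. It is at least $5$, and it is odd because $a\equiv3\pmod4$. The same applies to $t_2$ and $b$.
\end{proof}

\begin{remark}
The theorem applies, for example, when the coefficients are pairwise coprime and each is a product of five distinct primes congruent to $15$ modulo $16$. More generally, suppose that $aba'b'$ is squarefree with no prime factor below $37$. Then condition (3) follows from the Hasse--Weil bound, and almost all such quadruples satisfy condition (2). This shows that the family has positive density.
\end{remark}

\end{document}
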